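# Fixed-energy inverse scattering in the plane: global uniqueness and the sharp rate of decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an exponentially decaying potential on $\mathbb R^2$ is determined by its scattering amplitude at one positive energy, with no smallness or smoothness assumption. More generally, for a regular weight $w$, uniqueness holds among complex potentials decaying like $e^{-w(|x|)}$ if and only if $\int_1^\infty w(r)r^{-2}dr=\infty$. The proof also gives uniqueness in the planar inverse boundary value problem for the whole Kato class. The main tool is a contour identity in the spectral parameter that remains valid in the presence of Faddeev's exceptional points.

## 1. Introduction

Fix $E>0$ and consider $(-\Delta+v)\psi=E\psi$ on $\mathbb R^2$. For $k,l\in\mathbb R^2$ with $|k|^2=|l|^2=E$, the scattering solutions and the scattering amplitude are defined by

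$$\psi^+(x,k)=e^{ik\cdot x}-\frac i4\int H_0^{(1)}(\sqrt E|x-y|)\,v(y)\psi^+(y,k)\,dy,$$

$$f_v(k,l)=(2\pi)^{-2}\int e^{-il\cdot y}v(y)\psi^+(y,k)\,dy .$$

We call $E$ *regular* for $v$ if the homogeneous integral equation has no nonzero bounded continuous solution. This is the condition under which $f_v$ is defined. It is classical that every $E>0$ is regular when $v$ is real and $|v|\le C(1+|x|)^{-2-\varepsilon}$ (see [Ag, GN]).

### Known results

In dimensions three and higher, $f_v$ at one energy determines an exponentially decaying potential (Novikov [N2]; see also Eskin–Ralston [ER] and Uhlmann–Vasy [UV]). The planar problem is not overdetermined, and to my knowledge the corresponding statement has remained open. The best results were the following.

* **Exponential decay with smallness.** Novikov [N1] proved uniqueness for exponentially decaying potentials that are small relative to $E$. Grinevich and Novikov [GN, Theorem 3] showed that it suffices for one of the two potentials to be small.
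* **Large potentials with faster than Gaussian decay.** The compactly supported case follows from Bukhgeim [Bu]. Guillarmou, Salo and Tzou [GST] proved uniqueness for $C^{1,\alpha}$ potentials that are $O(e^{-\gamma|x|^2})$ for every $\gamma>0$. This decay assumption comes from Bukhgeim's quadratic phases.
* **Non-uniqueness.** There are nonzero real Schwartz potentials with $f_v=0$ at a given energy [GN].
* **Rough potentials on bounded domains.** Boundary data determine $v\in L^p$ for $p>4/3$ by [BTW], and for all $p>1$ by recent work of Cârstea–Wang [CW] and Feizmohammadi [Fe].

### New results

**Theorem A.** *Let $v_1,v_2$ be real measurable functions on $\mathbb R^2$ with $|v_j(x)|\le Ce^{-\alpha|x|}$ for some $C,\alpha>0$. If $f_{v_1}=f_{v_2}$ at one energy $E>0$, then $v_1=v_2$ almost everywhere.*

This is a special case of a sharp statement. A *weight* is a continuous nondecreasing function $w:[0,\infty)\to[0,\infty)$ such that

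* $w(0)=0$ and $w(r)/r$ is nonincreasing;
* for large $r$, $w$ is $C^1$ and $rw'(r)$ increases to $+\infty$.

A weight is subadditive, and $w(r)/\log r\to\infty$. We write $w(x)=w(|x|)$. Let $\mathcal K_w$ be the set of complex measurable functions $v$ for which $e^wv$ is in the Kato class, that is,

$$\lim_{\delta\to0}\ \sup_x\int_{|x-y|<\delta}\log\frac1{|x-y|}\;e^{w(y)}|v(y)|\,dy=0 .$$

It contains $e^{-w}L^p$ for $1<p\le\infty$. The decisive condition is

$$\int_1^\infty\frac{w(r)}{r^2}\,dr=\infty. \tag{QA}$$

**Theorem B.** *Let $w$ be a weight and $E>0$.*

1. *Assume (QA). If $v_1,v_2\in\mathcal K_w$, the energy $E$ is regular for both, and $f_{v_1}=f_{v_2}$ at $E$, then $v_1=v_2$.*
2. *If (QA) fails, there is a nonzero complex Schwartz potential with $|v|\le e^{-w}$ for which $E$ is regular and $f_v=0$.*

Theorem A follows by taking $w(r)=\alpha r$. Uniqueness still holds for $w(r)=\alpha r/\log(e+r)$, and it fails for $w(r)=\alpha r/\log^2(e+r)$. The examples in part 2 are complex; I do not prove that (QA) is necessary within real potentials.

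Part 1 follows from a completeness theorem for products of solutions.

**Theorem C.** *Let $w$ be a weight satisfying (QA), let $E>0$, and let $v_1,v_2,q\in\mathcal K_w$. Suppose that $\int q\,u_1u_2=0$ for all continuous solutions of $(-\Delta+v_j-E)u_j=0$ on $\mathbb R^2$ with $u_j=O(e^{w/3})$. Then $q=0$.*

**Corollary D.** *Let $\Omega\subset\mathbb R^2$ be a bounded Lipschitz domain. Let $v_1,v_2$ be complex potentials on $\Omega$ whose extensions by zero are in the Kato class. If the $H^1(\Omega)$ solutions of $(-\Delta+v_j)u=0$, $j=1,2$, have the same sets of Cauchy data, then $v_1=v_2$.*

This class contains $L\log L(\Omega)$, so it is strictly larger than the class $\bigcup_{p>1}L^p(\Omega)$ treated in [CW, Fe].

### Method and credits

We start from the mechanism used by Santacesaria [S], which goes back to Faddeev [Fa], Grinevich–Manakov [GM] and Novikov [N1]. The complex energy curve is parametrized by $\lambda\in\mathbb C\setminus\{0\}$, and the physical data lie on $|\lambda|=1$. The $\lambda$-derivative of Faddeev's Green operator has finite rank. This transports information to $\lambda=\infty$, where the potential can be read off.

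In [S] the transport is done by solving a $\bar\partial$ and non-local Riemann–Hilbert problem, with $E$ large so that there are no exceptional points. Lakshtanov, Novikov and Vainberg [LNV] allow exceptional points and obtain generic reconstruction for compactly supported potentials. Feizmohammadi [Fe] combines the $\bar\partial$-equation at large frequencies with unique continuation from outside the support.

Here the transport is done by Stokes' theorem. From the Green functions of the two operators we build a one-form in $\lambda$. Quasi-analytic continuation from $|\lambda|=1$ shows that it is closed; this step adapts the analytic continuation in [N2, ER, UV]. We remove its singularities by differentiating a Fredholm determinant. Its integral over every large circle then vanishes. The resulting identity, reminiscent of the bilinear identities of soliton theory [DJKM], forces $q=0$.

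The examples in Theorem B(2) combine the one-sided Fourier support idea of Loran and Mostafazadeh [LM] with a theorem of Ingham [In].

## 2. Notation and function spaces

Identify $\mathbb R^2$ with $\mathbb C$, so that $\Delta=4\partial\bar\partial$. A dilation replaces $w(r)$ by $w(cr)$ and preserves all hypotheses. We may therefore take $E=4$. Put

$$V_j=v_j/4,\qquad L_0=\partial\bar\partial+1,\qquad L_j=L_0-V_j .$$

Solutions are continuous functions that satisfy the equation in distributions. For $\lambda\ne0$ let

$$e_\lambda(z)=e^{i(\lambda z+\bar z/\lambda)},\qquad \lambda^*=-1/\bar\lambda .$$

Then $L_0e_\lambda=0$, $e_\lambda(x-y)=e_\lambda(x)e_{-\lambda}(y)$ and $e_{\lambda^*}=\overline{e_\lambda}$. For $|\lambda|=1$ these are the physical plane waves.

Let $\ell(z)=1+\log_+(1/|z|)$. We use the following Banach spaces, with their weighted supremum norms:

$$X_b=\{u\in C(\mathbb C):|u|\le Ce^{bw}\},\qquad Z_a=\{K\in C(\mathbb C\setminus\{0\}):|K|\le C\ell e^{aw}\}.$$

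We write $KV$ for the operator $u\mapsto K*(Vu)$.

**Lemma 1.** *Let $V\in\mathcal K_w$, $0\le a<b$ and $a+b<1$. For $K\in Z_a$, the operator $KV:X_b\to X_a$ has norm at most $C\|K\|_{Z_a}$, and it is compact as an operator on $X_b$.*

*Proof.* The Kato condition bounds the integrals of $e^w|V|$ over unit squares uniformly. Hence $e^{cw}V\in L^1$ for every $c<1$, and

$$\sup_x\int\ell(x-y)e^{cw(y)}|V(y)|\,dy<\infty .$$

Moreover, the contributions of the regions $|x-y|<\delta$ and $|y|>N$ tend to zero uniformly in $x$ as $\delta\to0$ and $N\to\infty$. The norm bound follows from $w(x-y)\le w(x)+w(y)$.

The same estimates show that $KV$ is a norm limit of operators in which $K$ is continuous on $\mathbb C$ and $V$ has compact support. Such an operator maps the unit ball of $X_b$ to a bounded, locally equicontinuous subset of $X_a$. By Arzelà–Ascoli this set is relatively compact in $X_b$. ∎

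## 3. Faddeev's Green function

For $|\lambda|\ge1$ and $z\neq0$ define

$$G_\lambda(z)=-\frac2\pi\operatorname{Re}\int_\lambda^\infty e_\zeta(z)\frac{d\zeta}{\zeta},\qquad g_\lambda=G_\lambda/e_\lambda .$$

The path avoids $0$ and ends with a half-line on which $\operatorname{Re}(i\zeta z)\to-\infty$. A change of path changes the integral by an integer multiple of $\oint e_\zeta\,d\zeta/\zeta=2\pi iJ_0(2|z|)$. This is purely imaginary, so $G_\lambda$ is well defined. The definition gives

$$G_\lambda(-z)=G_{-\lambda}(z),\qquad G_\lambda-G_{\lambda_0}=\frac2\pi\operatorname{Re}\int_{\lambda_0}^\lambda e_\zeta\frac{d\zeta}\zeta. \tag{1}$$

**Lemma 2.**

*(a) $G_\lambda\in W^{1,1}_{\rm loc}$ and $L_0G_\lambda=\delta_0$.*

*(b) $|g_\lambda|\le C\ell$ for $|\lambda|\ge1$.*

*(c) For $|\lambda|\ge2$,*

$$|g_\lambda(z)|\le\frac C{|\lambda||z|},\qquad \partial G_\lambda(z)=e_\lambda(z)\,\frac{1+\kappa(z,\lambda)}{\pi z},$$

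*where $\kappa$ is bounded, and $\kappa(z,\lambda)\to0$ as $|\lambda|\to\infty$ for each $z\ne0$.*

*Proof.* Put $r=|z|$ and $R=|\lambda|$, and substitute $s=-i\zeta z/r$. Then $e_\zeta(z)=e^{-r(s-1/s)}$, and the path starts at $s_0=-i\lambda z/r$, where $|s_0|=R$.

For (a) and (b), follow the shorter arc of $|s|=R$ from $s_0$ to $R$, and then the half-line $[R,\infty)$.

(a) When $R=1$ and $s_0=e^{i\varphi}$ with $|\varphi|\le\pi$, this gives

$$G_\lambda(z)=\frac2\pi\int_0^{|\varphi|}\sin(2r\sin\theta)\,d\theta-\frac2\pi\int_0^\infty e^{-2r\sinh\tau}d\tau .$$

Replacing $\lambda$ by $-\lambda$ replaces $|\varphi|$ by $\pi-|\varphi|$. Hence

$$\frac{G_1+G_{-1}}2=\frac1\pi\int_0^\pi\sin(2r\sin\theta)\,d\theta-\frac2\pi\int_0^\infty e^{-2r\sinh\tau}d\tau=Y_0(2r)$$

by Schläfli's formula [DLMF, 10.9.7]. The Bessel function $Y_0(2|z|)$ is a $W^{1,1}_{\rm loc}$ fundamental solution of $L_0$. By (1), every $G_\lambda$ differs from it by a smooth solution of $L_0u=0$.

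(b) Along the arc, $\operatorname{Re}(s-1/s)=(R-1/R)\cos(\arg s)$ is nondecreasing. At $s=R+\tau$ we have $s-1/s\ge R-1/R+\tau$. Therefore

$$|g_\lambda(z)|\le\frac2\pi\Big(\pi+\int_0^\infty\frac{e^{-r\tau}}{1+\tau}\,d\tau\Big)\le C\ell(z).$$

(c) Use instead the ray $s=s_0+\omega\tau$, $\tau\ge0$, with $\omega=e^{i\pi/4}$ if $\operatorname{Im}s_0\ge0$ and $\omega=e^{-i\pi/4}$ otherwise. On this ray $|s|\ge R/\sqrt2$. For $m=-1,0,1$,

$$A_m:=\int_\lambda^\infty e_\zeta(z)\zeta^{m-1}d\zeta=\frac{i\lambda^{m-1}e_\lambda(z)}z\,h_m,$$

where

$$h_m=r\omega\int_0^\infty\exp\Big(-r\omega\tau\Big(1+\frac1{ss_0}\Big)\Big)\Big(\frac s{s_0}\Big)^{m-1}d\tau .$$

For $R\ge2$ we have $\operatorname{Re}[\omega(1+1/(ss_0))]\ge1/\sqrt2-\sqrt2/4>1/3$ and $|s/s_0|^{m-1}\le2$. Thus $|h_m|\le6$, and $h_m\to1$ as $R\to\infty$ by dominated convergence.

Since $G_\lambda=-(A_0+\overline{A_0})/\pi$, the bound on $g_\lambda$ follows. To differentiate in $z$, keep the $\zeta$-path fixed for nearby $z$. This gives $\partial A_0=iA_1$ and $\bar\partial A_0=iA_{-1}$, so

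$$\pi\,\partial G_\lambda=\frac{e_\lambda h_1}z+\overline{\Big(\frac{e_\lambda h_{-1}}{\lambda^2z}\Big)}.$$

This proves (c). ∎

## 4. A quasi-analytic class

In Sections 4 and 5 we assume (QA). Set $m_0=1$ and

$$m_n=\sup_{r\ge0}\,(1+r/n)^ne^{-w(r)/8}\qquad(n\ge1).$$

Then $1\le m_n<\infty$. Concavity of the logarithm gives

$$(1+r/j)^j(1+r'/k)^k\le\Big(1+\frac{r+r'}{j+k}\Big)^{j+k}.$$

Together with the subadditivity of $w$, this yields

$$m_jm_k\le m_{j+k}. \tag{2}$$

We also have

$$\sum_{n\ge1}(n!\,m_n)^{-1/n}=\infty. \tag{3}$$

To prove (3), fix a large $r_0$. For large $n$ let $\rho_n$ be the smallest $r\ge r_0$ with $rw'(r)=8n$. Since $w'(r)\le w(r)/r\le C$ for $r\ge r_0$, we have $n\le C\rho_n$. The function $r^ne^{-w(r)/8}$ is nonincreasing for $r\ge\rho_n$. Hence

$$n!\,m_n\le\sup_r\,(n+r)^ne^{-w(r)/8}\le(C\rho_n)^n .$$

Finally,

$$\sum_n\frac1{\rho_n}=\int_{r_0}^\infty\frac{\#\{n:\rho_n\le r\}}{r^2}\,dr\ge\int_{r_0}^\infty\frac{rw'(r)/8-C}{r^2}\,dr ,$$

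and the last integral diverges by (QA) and an integration by parts.

Write $\lambda=e^t$, where $t=t_1+it_2$ lies in the half-cylinder

$$\Pi=\{t_1\ge0\}/2\pi i\mathbb Z .$$

We denote derivatives in $(t_1,t_2)$ by $D_1,D_2,D^\beta$. Open sets in $\Pi$ are relatively open, and smoothness is meant up to the boundary. A function is *flat* at a point if it vanishes there together with all its derivatives.

Let $O\subset\Pi$ be open and let $B$ be a Banach space. Define $Q(O,B)$ to be the set of smooth maps $F:O\to B$ such that locally, for some $C$ and some integer $k\ge0$,

$$\|D^\beta F\|\le C^{|\beta|+1}|\beta|!\,m_{|\beta|+k}\quad\text{for all }\beta .$$

Let $Q_0(O,B)$ be the subclass with $k=0$. It contains all real-analytic maps.

**Lemma 3.**

*(a) $Q$ and $Q_0$ are stable under sums and bounded bilinear products, and $Q$ is stable under differentiation.*

*(b) If an operator-valued map $F\in Q_0$ is invertible at every point, then $F^{-1}\in Q_0$.*

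*(c) If $O$ is connected and $F\in Q(O,\mathbb C)$ is flat at one point, possibly on $\partial\Pi$, then $F=0$.*

*Proof.* Part (a) follows from Leibniz's rule and (2).

For (b), put $F_\beta=D^\beta F/\beta!$. The Taylor coefficient of $F^{-1}$ of order $\beta$, with $|\beta|=n\ge1$, is

$$\sum(-1)^pF^{-1}F_{\beta_1}F^{-1}\cdots F_{\beta_p}F^{-1},$$

summed over ordered decompositions $\beta=\beta_1+\dots+\beta_p$ into nonzero multi-indices. There are at most $4^n$ terms. By (2), each is locally bounded by $C^{n+1}m_n$.

For (c) we use the Denjoy–Carleman theorem [H, Theorem 1.3.8]: if $\sum M_n^{-1/n}=\infty$, then a smooth function $h$ on a compact interval that satisfies $|h^{(n)}|\le C^{n+1}M_n$ for all $n$, and is flat at one point, vanishes identically.

Restrict $F$ to a short segment starting at a flat point, and take the $k$-fold primitive from that point. The result is flat there and satisfies these bounds with $M_n=n!\,m_n$. By (3) it vanishes. Thus the set of flat points is open. It is also closed. ∎

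**Lemma 4.** *The map $t\mapsto g_\lambda$ belongs to $Q_0(\Pi,Z_{1/8})$.*

*Proof.* Fix $z\ne0$ and $\lambda_0=\exp t^0$ with $t^0\in\Pi$. Put $\mathsf e(t)=e_{\exp t}(z)$ and $\tilde{\mathsf e}(t)=\overline{\mathsf e(\bar t)}$. By (1), $g_\lambda(z)$ is the restriction to $t'=\bar t$ of the entire function

$$(t,t')\longmapsto\frac1{\mathsf e(t)}\Big(G_{\lambda_0}(z)+\frac1\pi\int_{t^0}^t\mathsf e(\tau)\,d\tau+\frac1\pi\int_{\overline{t^0}}^{t'}\tilde{\mathsf e}(\tau)\,d\tau\Big).$$

Consider the bidisc of radius $\delta\le1$ about $(t^0,\overline{t^0})$. There $|\mathsf e(t)|$ and $|\tilde{\mathsf e}(t')|$ differ from $|\mathsf e(t^0)|$ by a factor of at most $e^{C\delta|z|}$, with $C$ locally uniform in $t^0$. By Lemma 2(b), the entire function is bounded on the bidisc by $C\ell(z)e^{C\delta|z|}$.

Cauchy's inequalities with $\delta=(1+|z|/n)^{-1}$ now give, for $|\beta|=n\ge1$,

$$|D^\beta g_\lambda(z)|\le C^{n+1}n!\,(1+|z|/n)^n\ell(z)\le C^{n+1}n!\,m_n\,\ell(z)e^{w(z)/8}.$$

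These bounds are locally uniform in $t$. By Taylor's formula they also imply smoothness in the norm of $Z_{1/8}$. ∎

## 5. Proof of Theorem C

Write $\langle u,u'\rangle=\int q\,uu'$. The hypothesis reads

$$\langle u_1,u_2\rangle=0\quad\text{whenever } u_j\in X_{1/3}\text{ and }L_ju_j=0. \tag{4}$$

Put $X=X_{1/4}$. A *smooth family of sign $\pm$* is a function of $(t,z)$ that, locally in $t$, is a finite sum of terms

$$e_{\pm\lambda}(z)\,p(z,\bar z)\,\mu(t)(z),$$

where $p$ is a polynomial and $\mu$ is a smooth $X$-valued map. We call it a *$Q$-family* if the maps $\mu$ are of class $Q$. The following facts follow from the definition, Lemma 3(a), and $w(r)/\log r\to\infty$.

* Each kind of family is stable under $D^\beta$ and under multiplication by scalar functions of $t$ of the same class. On families, $D^\beta$ commutes with $L_j$.
* A family of sign $\pm$ takes values in $e_{\pm\lambda}X_{1/3}$. In particular, its values on $\partial\Pi$ lie in $X_{1/3}$.
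* If $u,u'$ are families of opposite signs, the exponentials cancel in $uu'$. So $\langle u,u'\rangle$ is smooth in $t$ and obeys Leibniz's rule. For $Q$-families it is of class $Q$.

### Step 1. Green potentials and the exceptional set

Use Lemma 2(b) and the Kato condition for $|x-y|<\delta$, and Lemma 2(c) for $|x-y|\ge\delta$. This shows that

$$\varepsilon(\lambda):=\sup_x\int|g_\lambda(x-y)|\,(|V_1|+|V_2|+|q|)(y)\,dy\longrightarrow0\quad\text{as }|\lambda|\to\infty. \tag{5}$$

By Lemmas 1 and 4, the operators $T_1(t)=g_{-\lambda}V_1$ and $T_2(t)=g_\lambda V_2$ are compact on $X$ and of class $Q_0$ in $t$. Let $\mathcal R\subset\Pi$ be the open set where both $I-T_j(t)$ are invertible. Any null vector lies in $X_0$, by Lemmas 1 and 2(b). Hence (5) shows that $\mathcal R$ contains every $t$ with $t_1$ large. The exceptional set $\Pi\setminus\mathcal R$ is therefore compact.

Fix $\phi_1,\phi_2\in C_c^\infty(\mathbb C)$. On $\mathcal R$ define

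$$U_1=e_{-\lambda}(I-T_1)^{-1}[g_{-\lambda}*(e_\lambda\phi_1)],\qquad U_2=e_\lambda(I-T_2)^{-1}[g_\lambda*(e_{-\lambda}\phi_2)].$$

The expressions in square brackets belong to $Q_0(\Pi,X)$, because $e_{\pm\lambda}\phi_j$ is real-analytic in $t$ and has fixed compact support. So $U_1$ and $U_2$ are $Q$-families on $\mathcal R$, of signs $-$ and $+$. They satisfy

$$U_1=G_{-\lambda}*(\phi_1+V_1U_1),\qquad U_2=G_\lambda*(\phi_2+V_2U_2). \tag{6}$$

Consequently

$$L_jU_j=\phi_j,\qquad L_jD^\beta U_j=0\quad(\beta\ne0). \tag{7}$$

**Claim.** *Each $t^0\in\Pi$ has a connected open neighbourhood $O$ and a function $\Theta\in Q_0(O,\mathbb C)$ such that $\mathcal R\cap O=\{\Theta\ne0\}$ and both $\Theta U_j$ extend to $Q$-families on $O$.*

Since $I-T_j(t^0)$ is Fredholm of index zero, there are bounded maps $P:\mathbb C^N\to X$ and $P':X\to\mathbb C^N$ for which $I-T_j(t^0)+PP'$ is invertible. By Lemma 3(b), $W=(I-T_j+PP')^{-1}$ is of class $Q_0$ near $t^0$. The operator $I-T_j$ is invertible exactly where $\Theta_j=\det(I_N-P'WP)$ is nonzero, and there

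$$(I-T_j)^{-1}=W+WP(I_N-P'WP)^{-1}P'W .$$

Cramer's rule proves the claim with $\Theta=\Theta_1\Theta_2$.

The interior of $\Pi\setminus\mathcal R$ is closed. Indeed, near a limit point of it, $\Theta$ vanishes on a nonempty open set, and hence on $O$ by Lemma 3(c). Since $\Pi$ is connected and $\mathcal R\ne\emptyset$, this interior is empty. Thus $\mathcal R$ is dense. By Lemma 3(c) again, *each $\Theta$ is nowhere flat*.

### Step 2. Continuation of the orthogonality

We show that

$$\langle D^\beta U_1,D^\gamma U_2\rangle=0\quad\text{on }\mathcal R,\qquad\text{for all }\beta\ne0,\ \gamma\ne0. \tag{8}$$

Take $O$ and $\Theta$ as in the claim. For $i=1,2$ and $n\ge1$ we have the identity

$$\Theta^{n+1}D_iu=\Theta\,D_i(\Theta^nu)-n(D_i\Theta)\,\Theta^nu .$$

By induction, it shows that

$$u_1=\Theta^{|\beta|+1}D^\beta U_1,\qquad u_2=\Theta^{|\gamma|+1}D^\gamma U_2$$

extend to $Q$-families on $O$. By (7) and the density of $\mathcal R$, they satisfy $L_ju_j=0$ for every $t\in O$. So do all their $t$-derivatives.

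Suppose that $O$ contains a point of $\partial\Pi$, exceptional or not. At that point all these derivatives lie in $X_{1/3}$. By (4) and Leibniz's rule, $\langle u_1,u_2\rangle$ is flat there. By Lemma 3(c) it vanishes on $O$.

Now let $\mathcal S$ be the set of points having a neighbourhood $O'$ such that (8) holds on $\mathcal R\cap O'$. This set is open, and we have just shown that it is nonempty. If $t^0\in\overline{\mathcal S}$, then $\langle u_1,u_2\rangle$ vanishes on a nonempty open subset of the neighbourhood $O$ of $t^0$, and hence on all of $O$. So $\mathcal S$ is closed, and $\mathcal S=\Pi$. This proves (8).

### Step 3. Removal of the singularities, and Stokes' theorem

Let $t^0$ be exceptional. Choose $\beta$ with $D^\beta\Theta(t^0)\ne0$, and near $t^0$ put

$$U_j^{\rm loc}=\frac{D^\beta(\Theta U_j)}{D^\beta\Theta}.$$

This is a smooth family in a full neighbourhood of $t^0$ in $\Pi$. The equation $L_j(\Theta U_j)=\Theta\phi_j$ holds there by density, so $L_jU_j^{\rm loc}=\phi_j$. At points of $\mathcal R$, Leibniz's rule gives

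$$U_j^{\rm loc}=U_j+\sum_{0\ne\gamma\le\beta}\binom\beta\gamma\frac{D^{\beta-\gamma}\Theta}{D^\beta\Theta}\,D^\gamma U_j .$$

Cover the compact exceptional set by finitely many such neighbourhoods. Glue these local families and $U_j$ with a smooth partition of unity in $t$. We obtain smooth families $\widetilde U_j$ on all of $\Pi$ with the following properties:

1. $L_j\widetilde U_j=\phi_j$ for every $t\in\Pi$.
2. $\widetilde U_j=U_j$ for $|\lambda|\ge R_0$, where $R_0$ does not depend on $\phi_1,\phi_2$.
3. On $\mathcal R$, the difference $\widetilde U_j-U_j$ is a finite sum $\sum_{\gamma\ne0}c_\gamma(t)D^\gamma U_j$ with smooth scalar coefficients.

Consider the smooth one-form

$$\eta=\langle\widetilde U_1,D_1\widetilde U_2\rangle\,dt_1+\langle\widetilde U_1,D_2\widetilde U_2\rangle\,dt_2$$

on $\Pi$. Its differential is

$$d\eta=\big(\langle D_1\widetilde U_1,D_2\widetilde U_2\rangle-\langle D_2\widetilde U_1,D_1\widetilde U_2\rangle\big)\,dt_1\wedge dt_2 .$$

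By property 3, on $\mathcal R$ each first derivative of $\widetilde U_j$ is a linear combination of the $D^\gamma U_j$ with $\gamma\ne0$. So $d\eta=0$ on $\mathcal R$ by (8), and on $\Pi$ by density.

For $t\in\partial\Pi$, the functions $\widetilde U_1(t)-\widetilde U_1(0)$ and $D_2\widetilde U_2(t)$ lie in $X_{1/3}$. By property 1 they solve the homogeneous equations. Hence (4) gives

$$\int_{\partial\Pi}\eta=\int_0^{2\pi}\frac d{dt_2}\big\langle\widetilde U_1(0),\widetilde U_2(it_2)\big\rangle\,dt_2=0 .$$

Stokes' theorem and property 2 now yield

$$\int_{|\lambda|=R}\langle U_1,D_2U_2\rangle\,dt_2=0\qquad(R\ge R_0). \tag{9}$$

### Step 4. A bilinear identity

Increase $R_0$ so that $R_0\ge2$ and $\varepsilon(\lambda)\le1/2$ for $|\lambda|\ge R_0$. For such $\lambda$ and for $\nu\in\{\lambda,\lambda^*\}$ we have $|e_\nu|=|e_\lambda|$. By contraction, the equations

$$\psi_{\pm\nu}=e_{\pm\nu}+G_{\pm\lambda}*(V_2\psi_{\pm\nu}),\qquad \Psi_\nu=G_\lambda*(q\psi_\nu+V_1\Psi_\nu) \tag{10}$$

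have unique solutions $\psi_{\pm\nu}\in e_{\pm\lambda}X_0$ and $\Psi_\nu\in e_\lambda X_0$. These are jointly continuous in $(\lambda,z)$, because $e_\nu/e_\lambda\in X$ and the operators $(I-g_\lambda V_j)^{-1}$ and $g_\lambda q$ on $X$ depend continuously on $\lambda$. By (5),

$$\psi_{\pm\nu}/e_{\pm\nu}\to1,\qquad\Psi_\nu/e_\nu\to0\qquad\text{uniformly in }z\text{ as }|\lambda|\to\infty. \tag{11}$$

If $F/e_\lambda$ and $F'/e_{-\lambda}$ belong to $\mathcal K_w$, then (1), Lemma 2(b) and Fubini's theorem give

$$\int F'\,(G_\lambda*F)=\int F\,(G_{-\lambda}*F').$$

Apply this to the pairs

$$(F,F')=(\phi_2+V_2U_2,\ V_2\psi_{-\nu})\quad\text{and}\quad(F,F')=(q\psi_\nu+V_1\Psi_\nu,\ \phi_1+V_1U_1).$$

They are admissible, since (6) and Lemma 1 show that $U_2/e_\lambda$ and $U_1/e_{-\lambda}$ are bounded. Using (6) and (10), and cancelling equal terms, we get

$$c_\nu:=\int e_{-\nu}(\phi_2+V_2U_2)=\int\phi_2\psi_{-\nu},\qquad\langle U_1,\psi_\nu\rangle=\int\phi_1\Psi_\nu. \tag{12}$$

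By (1), $D_2G_\lambda=\frac i\pi(e_\lambda-e_{\lambda^*})$. Differentiate the second equation in (6) under the integral sign, as Lemmas 1 and 4 permit. This gives

$$D_2U_2=\frac i\pi(c_\lambda e_\lambda-c_{\lambda^*}e_{\lambda^*})+G_\lambda*(V_2D_2U_2).$$

Since $D_2U_2\in e_\lambda X_{1/3}$, Lemmas 1 and 2(b) place the right side in $e_\lambda X_0$. Uniqueness in that space implies

$$D_2U_2=\frac i\pi(c_\lambda\psi_\lambda-c_{\lambda^*}\psi_{\lambda^*}).$$

Insert this into (9) and use (12). Since $\phi_1$ and $\phi_2$ are arbitrary, we obtain

$$\int_{|\lambda|=R}\big[\Psi_\lambda(x)\psi_{-\lambda}(y)-\Psi_{\lambda^*}(x)\psi_{-\lambda^*}(y)\big]\,dt_2=0 \tag{13}$$

for all $x,y\in\mathbb C$ and all $R\ge R_0$.

### Step 5. The limit $R\to\infty$

The function

$$M(x)=\int\frac{|q(y)|+|V_1(y)|}{|x-y|}\,dy$$

is locally integrable, and so is finite almost everywhere. By Lemma 2,

$$\partial\Psi_\nu=(\partial G_\lambda)*(q\psi_\nu+V_1\Psi_\nu),\qquad|\partial\Psi_\nu|\le C|e_\lambda|M .$$

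We may therefore apply $\partial_x$ under the integral in (13). Do this for all integers $R\ge R_0$ and all $y$ in a countable dense set. There is a set of $x$ of full measure on which $M(x)<\infty$ and all the differentiated identities hold.

Fix such an $x$. The differentiated identities are continuous in $y$, so they hold for $y=x$:

$$\int_{|\lambda|=R}\partial\Psi_\lambda(x)\,\psi_{-\lambda}(x)\,dt_2=\int_{|\lambda|=R}\partial\Psi_{\lambda^*}(x)\,\psi_{-\lambda^*}(x)\,dt_2. \tag{14}$$

By (11), Lemma 2(c) and dominated convergence,

$$\partial\Psi_\nu(x)\,\psi_{-\nu}(x)=\int\frac{e_\lambda(x-y)}{e_\nu(x-y)}\,\frac{q(y)}{\pi(x-y)}\,dy+o(1)$$

as $|\lambda|\to\infty$, uniformly in $\arg\lambda$.

For $\nu=\lambda$, the quotient of exponentials equals $1$. For $\nu=\lambda^*$, it equals $\exp\big(2i\operatorname{Re}[(\lambda+1/\bar\lambda)(x-y)]\big)$, and the integral tends to zero by the Riemann–Lebesgue lemma. Letting $R\to\infty$ in (14) gives

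$$\int\frac{q(y)}{\pi(x-y)}\,dy=0\quad\text{for almost every }x .$$

Since $1/(\pi z)$ is a fundamental solution of $\bar\partial$ and $q\in L^1$, it follows that $q=0$. ∎

## 6. Proofs of Theorem B and Corollary D

Let $G^+(z)=-iH_0^{(1)}(2|z|)$. This is the outgoing fundamental solution of $L_0$, and it belongs to $Z_0$.

### Proof of Theorem B(1)

By Lemma 1, $G^+V_j$ is compact on $X_{2/5}$ and has range in $X_0$. Since $E$ is regular, $S_j=(I-G^+V_j)^{-1}$ exists on $X_{2/5}$. Define a bounded bilinear form on $X_{2/5}$ by

$$B_j(h,h')=\int h'\,V_jS_jh .$$

With $u=S_jh$ and $u'=S_jh'$,

$$B_j(h,h')=\int V_juu'-\iint G^+(x-y)(V_ju)(x)(V_ju')(y)\,dx\,dy ,$$

so $B_j$ is symmetric.

Equality of the amplitudes means that $B_1(e_\lambda,e_\nu)=B_2(e_\lambda,e_\nu)$ for $|\lambda|=|\nu|=1$. Hence $B_1=B_2$ on $\mathcal H\times\mathcal H$, where $\mathcal H$ is the closed span of these plane waves in $X_{2/5}$.

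Every solution $h\in X_{1/3}$ of $L_0h=0$ lies in $\mathcal H$. To see this, take the Fejér means of $h$ in the polar angle. They are bounded in $X_{1/3}$ and converge to $h$ locally uniformly, so they converge in $X_{2/5}$. Each is a finite linear combination of the functions $J_n(2r)e^{in\theta}$. These are integrals of plane waves, and so belong to $\mathcal H$.

Now let $u_j\in X_{1/3}$ solve $L_ju_j=0$, and put $h_j=u_j-G^+*(V_ju_j)$. Then $h_j\in X_{1/3}$ and $L_0h_j=0$, so $h_j\in\mathcal H$. Also $u_j=S_jh_j$. Therefore

$$0=B_1(h_1,h_2)-B_2(h_2,h_1)=\int h_2V_1u_1-\int h_1V_2u_2=\int(V_1-V_2)u_1u_2 .$$

In the last equality the double integrals cancel because $G^+$ is even. Theorem C with $q=V_1-V_2$ gives $v_1=v_2$. ∎

### Proof of Theorem B(2)

Ingham's theorem [In] states the following. If $\theta>0$ decreases to zero and $\int_1^\infty\theta(r)\,dr/r<\infty$, then there is a nonzero compactly supported continuous function on $\mathbb R$ whose Fourier transform $F$ satisfies $F(s)=O(e^{-|s|\theta(|s|)})$.

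If (QA) fails, this applies to $\theta(r)=w(r)/r$. Put

$$V(x)=\epsilon\,e^{iNx_1}F(x_1)F(x_2).$$

By subadditivity, $|V|\le C\epsilon e^{-w}$. The Fourier transform of $V$ is thus smooth, and it is compactly supported, so $V$ is a Schwartz function. Choose $N$ so that $\operatorname{supp}\widehat V\subset\{\xi_1>5\}$. Choose $\epsilon>0$ so that $|4V|\le e^{-w}$ and $G^+V$ is a contraction on $X_0$. Then $E=4$ is regular for $v=4V$, and the Born series converges.

For $|\lambda|=1$ let $F_n=V(G^+V)^ne_\lambda$. We claim that $\widehat{F_n}\in C_c^\infty(\{\xi_1>3\})$ for all $n\ge0$.

This holds for $n=0$, because $e_\lambda$ has frequency of length $2$. Suppose it holds for $n$. The symbol $1-|\xi|^2/4$ of $L_0$ does not vanish on $\{\xi_1>3\}$. Hence $F_n=L_0u$ for a Schwartz function $u$ with the same Fourier support as $F_n$. Then $G^+*F_n=u$, and $F_{n+1}=Vu$ has the claimed property.

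Every $\widehat{F_n}$ therefore vanishes on $|\xi|=2$. So every term in the Born series for $f_v$ is zero. ∎

### Proof of Corollary D

A Kato class potential satisfies $\int|v||\varphi|^2\le C\|\varphi\|^2_{H^1(\mathbb R^2)}$ (see [AS]). The symmetric bilinear forms

$$a_j(u,\varphi)=\int_\Omega(\nabla u\cdot\nabla\varphi+v_ju\varphi)$$

are therefore bounded on $H^1(\Omega)$. They define the normal derivatives of solutions in the usual way.

Let $u_j\in H^1(\Omega)$ solve $(-\Delta+v_j)u_j=0$. Choose a solution $u'$ of the second equation with the same Cauchy data as $u_1$. Then $a_1(u_1,u_2)=a_2(u',u_2)=a_2(u_1,u_2)$, where the last step uses $u'-u_1\in H_0^1(\Omega)$. That is,

$$\int_\Omega(v_1-v_2)u_1u_2=0. \tag{15}$$

Apply Theorem C with $E=4$, $w(r)=r$, the potentials $(v_j+4)\mathbf 1_\Omega$, and $q=(v_1-v_2)\mathbf 1_\Omega$. A continuous global solution $u$ has $\Delta u\in H^{-1}_{\rm loc}$, by the form bound and the Cauchy–Schwarz inequality. It therefore restricts to an $H^1(\Omega)$ solution of $(-\Delta+v_j)u=0$. So (15) gives the hypothesis of Theorem C, and $q=0$. ∎
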